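# Counting eigenvalues at every Landau level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fournais, Frank, Goffeng, Kachmar and Sundqvist bounded the number of Robin eigenvalues below the lowest Landau level from below by the magnetic flux. We extend their theorem to every Landau level, prove a matching Dirichlet upper bound, and allow curved metrics. On simply connected domains this yields the magnetic Pólya inequalities and a Pólya inequality for the Robin Laplacian. On such domains we also determine the Robin count at each Landau level of a strong constant field with bounded remainder, and exactly away from resonances. For the Neumann problem on a disc we obtain an exact formula at all field strengths.

## 1. Introduction

### 1.1 Setting

Unless stated otherwise, $\Omega\subset\mathbb R^2=\mathbb C$ is bounded and connected, with $C^\infty$ boundary $\Gamma=\Gamma_0\cup\dots\cup\Gamma_d$, where $\Gamma_0$ is the outer component. Let $\mathbf n$ be the outer unit normal and $\tau=i\mathbf n$ the unit tangent. Let $A\in C^\infty(\overline\Omega;\mathbb R^2)$, $B=\operatorname{curl}A$ and $g\in C^\infty(\Gamma;\mathbb R)$. The form
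$$q(u)=\int_\Omega\big(|(-i\nabla-A)u|^2-B|u|^2\big)\,dx+\int_\Gamma g|u|^2\,ds$$
on $H^1(\Omega)$ defines the Robin Pauli operator $H_{A,g}$. Its restriction to $H^1_0(\Omega)$ defines $H_A^D$. Put
$$\Phi_\alpha=\frac1{2\pi}\int_{\Gamma_\alpha}\tau\cdot A\,ds,\qquad \Phi_{g,\alpha}=\frac1{2\pi}\int_{\Gamma_\alpha}g\,ds,$$
and let $\Phi=\frac1{2\pi}\int_\Omega B$ and $\Phi_g$ be their sums over $\alpha$.

We write $N_<(H,E)$ and $N_\le(H,E)$ for the number of eigenvalues $<E$ and $\le E$. For constant $B>0$, the Neumann and Dirichlet magnetic Laplacians are $L^N=H_{A,0}+B$ and $L^D=H^D_A+B$. The Landau levels are $(2k-1)B$, $k\ge1$.

### 1.2 Previous results

**The lowest level.** Fournais, Frank, Goffeng, Kachmar and Sundqvist [1, Theorem 1.1] proved
$$N_<(H_{A,g},0)\ge-d+\sum_\alpha\lceil\Phi_\alpha-\Phi_{g,\alpha}\rceil.\tag{1.1}$$
They showed that equality holds on a disc with $g=0$ and a radial, nonincreasing field $B\ge0$. They deduced $N_<(L^N,B)=\Phi+o(B)$ as $B\to\infty$. They left open the higher Landau levels, and two-term asymptotics at any Landau level on general domains.

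**Higher levels.** For constant fields, the magnetic Pólya inequalities compare the counting functions with $k\Phi$. They were proved for *tiling* domains by Frank, Loss and Weidl [2] (Dirichlet) and Frank [3] (Neumann). Baur [4] recently found an exact Dirichlet count at the Landau levels of the *disc*, which gave the first non-tiling example. He conjectured a Neumann counterpart [4, Conjecture 6.4].

**Zero field.** Tang and Wang [5, 6] proved the strict Dirichlet and Neumann Pólya inequalities for simply connected planar domains (Lipschitz in the Neumann case). They use a unitary transport on $\ell^2$ along the boundary. See also [7].

### 1.3 New results

**Theorem 1.** *Let $k\ge1$ be an integer and $b>0$.*

*(a) If $B\le b$ on $\Omega$, then*
$$N_<\big(H_{A,g},\,2(k-1)b\big)\ \ge\ -kd+\sum_{\alpha=0}^d\lceil k\Phi_\alpha-\Phi_{g,\alpha}\rceil .$$

*(b) If $B\ge b$ on $\Omega$, then*
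$$N_\le\big(H_A^D,\,2kb\big)\ \le\ kd+\sum_{\alpha=0}^d\lfloor k\Phi_\alpha\rfloor .$$

Inequality (1.1) is the case $k=1$ of (a).

The next theorem shows how sharp (a) is. Let $d=0$ and let $B>0$ be constant. Let $M(s)$ be the Hermitian tridiagonal matrix, with indices $0,\dots,k-1$, given by
$$M_{00}=\tau\cdot A-g,\qquad M_{jj}=\tau\cdot A\quad(j\ge1),$$
$$M_{10}=\tau\sqrt{B(k-1)},\qquad M_{j,j-1}=\tau\sqrt{B(k-j)/2}\quad(j\ge2).$$
In the second line $\tau$ is a complex number. Solve $Y'=iMY$, $Y(0)=I$, along $\Gamma$. Write the eigenvalues of $Y(|\Gamma|)$ as $e^{-2\pi i\delta_l}$ with $\delta_1,\dots,\delta_k\in[0,1)$.

**Theorem 2.** *Let $d=0$, let $B>0$ be constant, and put $N=N_<(H_{A,g},2(k-1)B)$.*

*(a) Fix $\Omega$, $g$, $k$ and $P>0$. For all sufficiently large $B$,*
$$0\le N-\Big(k\Phi-\Phi_g+\sum_l\delta_l\Big)\le\#\{l:\delta_l<B^{-P}\}.$$

*(b) Let $\Omega$ be a disc and $g=0$. For every $B>0$ and $k\ge1$,*
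$$N=k\Phi+\sum_l\delta_l=\frac{k(k-1)}2+\sum_l\lceil\nu_l\rceil .$$
*Here $\nu_1,\dots,\nu_k$ are the eigenvalues of the symmetric tridiagonal matrix $\mathsf J$ with diagonal $\Phi,\Phi-1,\dots,\Phi-k+1$ and off-diagonal $\sqrt{2(k-1)\Phi},\sqrt{(k-2)\Phi},\dots,\sqrt\Phi$.*

Part (a) gives $N_<(L^N,(2k-1)B)=k\Phi+O(1)$, so the boundary term of order $B^{1/2}$ vanishes at every Landau level. For $k=1$ it replaces the remainder $o(B)$ of [1] by
$$\lceil\Phi\rceil\le N_<(L^N,B)\le\lceil\Phi+B^{-P}\rceil.$$
Part (b) is a Neumann counterpart of Baur's formula.

**Corollary 3 (magnetic Pólya inequalities).** *Let $\Omega$ be simply connected and $B>0$ constant. For all $k\ge1$,*
$$N_\le\big(L^D,(2k+1)B\big)\ \le\ \frac{kB|\Omega|}{2\pi}\ \le\ N_<\big(L^N,(2k-1)B\big).$$
*With $N_<$ in place of $N_\le$, the first inequality holds for every simply connected domain of finite area. With $N_\le$ in place of $N_<$, the second holds for every bounded simply connected domain for which $H^1(\Omega)\subset L^2(\Omega)$ is compact.*

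**Corollary 4 (Robin–Pólya inequality).** *Let $\Omega$ be simply connected. Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of the Robin Laplacian $H_{0,g}$. For all $n\ge0$,*
$$|\Omega|\,\lambda_{n+1}\le\max\Big\{0,\ 4\pi n+2\int_\Gamma g\,ds\Big\}.$$

The case $g=0$ is the non-strict form of the inequality of [6], for smooth domains.

Theorem 1 is the flat case of a result for surfaces. Let $\rho>0$ be smooth on $\overline\Omega$, and let $K=-\Delta\log\rho/(2\rho)$ be the curvature of the metric $\rho|dz|^2$. Put
$$\Psi_\alpha=-\frac1{4\pi}\int_{\Gamma_\alpha}\partial_{\mathbf n}\log\rho\,ds,\qquad\text{so that}\qquad\sum_\alpha\Psi_\alpha=\frac1{2\pi}\int_\Omega K\rho\,dx.$$

**Theorem 5.** *Let $H_{A,g}$ and $H_A^D$ be defined by $q$ in $L^2(\Omega,\rho\,dx)$. Let $b,\kappa\in\mathbb R$, $k\ge1$, and $E_j=2jb+j(j+1)\kappa$.*

*(a) If $B\le b\rho$, $K\le\kappa$ and $E_0<\dots<E_{k-1}$, then*
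$$N_<(H_{A,g},E_{k-1})\ge-kd+\sum_\alpha\Big\lceil k\Phi_\alpha+\tfrac{k(k-1)}2\Psi_\alpha-\Phi_{g,\alpha}\Big\rceil.$$

*(b) If $B\ge b\rho$, $K\ge\kappa$ and $E_0<\dots<E_k$, then*
$$N_\le(H^D_A,E_k)\le kd+\sum_\alpha\Big\lfloor k\Phi_\alpha+\tfrac{k(k+1)}2\Psi_\alpha\Big\rfloor.$$

For example, take $A=0$, $g=0$, $b=0$ and $\kappa=1$. By stereographic projection, every smooth Jordan domain in the unit sphere satisfies
$$N_\le\big(-\Delta^D,n(n+1)\big)\le\frac{n(n+1)|\Omega|}{4\pi}\le N_<\big(-\Delta^N,n(n+1)\big)\qquad(n\ge1).$$
For the hemisphere all three quantities equal $n(n+1)/2$.

**Method.** As in [1], we reduce to a first-order boundary operator and use an index theorem. The new ingredient is a sum-of-squares identity for a ladder of $k$ functions (Proposition 6). Its boundary term is a finite-dimensional magnetic analogue of the transport in [5, 6]. The limit $B\to0$ behind Corollary 4 was used for the Dirichlet disc in [4]. For $d\ge1$ the term $kd$ diverges in this limit, so we make no claim about Pólya's conjecture for multiply connected domains.

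## 2. The ladder identity

Norms and inner products are those of unweighted $L^2$, linear in the first entry. Put
$$a=-2i\bar\partial-(A_1+iA_2),\qquad a^\dagger=-2i\partial-(A_1-iA_2).$$
Then $aa^\dagger-a^\dagger a=2B$. On $\Gamma$ we have $T:=-i\partial_s-\tau\cdot A=\frac12(\bar\tau a+\tau a^\dagger)$. Green's formula reads
$$\langle au,v\rangle-\langle u,a^\dagger v\rangle=-\int_\Gamma\tau u\bar v\,ds.\tag{2.1}$$
Applying it to the pairs $(u,au)$ and $(a^\dagger u,u)$ gives
$$\|a^\dagger u\|^2=\|au\|^2+2\int_\Omega B|u|^2+2\langle Tu,u\rangle_\Gamma.\tag{2.2}$$
Since $\|au\|^2+\|a^\dagger u\|^2=2\|(-i\nabla-A)u\|^2$, we recover [1, Proposition 3.1]:
$$q(u)=\|au\|^2+\langle(T+g)u,u\rangle_\Gamma.\tag{2.3}$$

Work in the setting of Theorem 5, with $E_0<\dots<E_{k-1}$. Let $a_j$, $a_j^\dagger$, $T_j$ be the operators above for the potential
$$A^{(j)}=A+\tfrac j2(\partial_2\log\rho,-\partial_1\log\rho).$$
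Its field is $B+jK\rho$, its circulation along $\Gamma_\alpha$ is $2\pi(\Phi_\alpha+j\Psi_\alpha)$, and $a_j=\rho^{j/2}a\rho^{-j/2}$. Define
$$c_j=\sqrt{(E_{k-1}-E_{j-1})\rho}\quad(1\le j\le k),\qquad W_j=b\rho-B+j(\kappa-K)\rho.$$
Then $c_k=0$, and for $1\le j\le k-1$,
$$c_ja_{j-1}=a_jc_j,\qquad c_j^2-c_{j+1}^2=2(b+j\kappa)\rho.\tag{2.4}$$

For $U=(u_0,\dots,u_{k-1})\in C^\infty(\overline\Omega;\mathbb C^k)$, with $u_k=0$, set
$$p_j=a_{j-1}u_{j-1}-c_ju_j\quad(1\le j\le k),\qquad r_j=a_j^\dagger u_j-c_ju_{j-1}\quad(1\le j\le k-1).$$
Let $\Sigma=\operatorname{diag}(1,\sqrt2,\dots,\sqrt2)$. Let $M$ be the Hermitian tridiagonal matrix on $\Gamma$ with
$$M_{00}=\tau\cdot A-g,\qquad M_{jj}=\tau\cdot A^{(j)},\qquad M_{j,j-1}=\frac{\tau c_j}{\Sigma_{jj}\Sigma_{j-1,j-1}}\qquad(j\ge1).$$
For $\rho=1$, $\kappa=0$, $B=b$ this is the matrix of Theorem 2. Finally, put
$$Q(u)=q(u)-E_{k-1}\int_\Omega\rho|u|^2,\qquad \mathfrak b_M(V)=\int_\Gamma\langle(-i\partial_s-M)V,V\rangle_{\mathbb C^k}\,ds.$$

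**Proposition 6.** *For every smooth $U$,*
$$Q(u_0)+\sum_{j=1}^{k-1}\Big(\|r_j\|^2+2\int_\Omega W_j|u_j|^2\Big)=\sum_{j=1}^k\|p_j\|^2+\mathfrak b_M(\Sigma U).\tag{2.5}$$

*Proof.* Let $\mathcal E_j=\|a_ju_j\|^2-\|c_{j+1}u_j\|^2$. For $1\le j\le k-1$, expand the squares and apply (2.1), for $a_j$, to the pair $(c_ju_{j-1},u_j)$. Using (2.4), we get
$$\|r_j\|^2-\|p_j\|^2=\|a_j^\dagger u_j\|^2-\|c_ju_j\|^2-\mathcal E_{j-1}-2\operatorname{Re}\int_\Gamma\tau c_ju_{j-1}\bar u_j.$$
By (2.2) and (2.4),
$$\|a_j^\dagger u_j\|^2-\|c_ju_j\|^2=\mathcal E_j-2\int_\Omega W_j|u_j|^2+2\langle T_ju_j,u_j\rangle_\Gamma.$$
Sum over $j$. The $\mathcal E_j$ telescope. We have $\mathcal E_{k-1}=\|p_k\|^2$, and (2.3) gives $\mathcal E_0=Q(u_0)-\langle(T_0+g)u_0,u_0\rangle_\Gamma$. This yields (2.5) with boundary term
$$\langle(T_0+g)u_0,u_0\rangle_\Gamma+2\sum_{j\ge1}\langle T_ju_j,u_j\rangle_\Gamma-2\sum_{j\ge1}\operatorname{Re}\int_\Gamma\tau c_ju_{j-1}\bar u_j,$$
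which equals $\mathfrak b_M(\Sigma U)$. ∎

## 3. An index lemma

Let $\mathbb H\subset L^2(\mathbb R/2\pi\mathbb Z;\mathbb C^k)$ be the Hardy space, spanned by the Fourier modes $\ge0$. Let $\Pi_+$ be the projection onto $\mathbb H$, and $\Pi_-=1-\Pi_+$.

We use the Gohberg–Krein theorem [8]: *for a continuous invertible matrix function $S$, the operator $h\mapsto\Pi_+Sh$ on $\mathbb H$ is Fredholm, of index $-\operatorname{wind}\det S$.*

We also need a regularity remark. If $S$ and $\Pi_+Sh$ are smooth, then so is $h$. Indeed $h=S^{-1}(\Pi_+Sh+\Pi_-Sh)$, and $\Pi_-S\Pi_+$ is smoothing.

**Boundary gauge.** Let $M$ be any smooth Hermitian $k\times k$ matrix function on $\Gamma_\alpha$. Parametrize $\Gamma_\alpha$ by $t\in\mathbb R/2\pi\mathbb Z$, preserving orientation. Put $\widetilde M=M\,ds/dt$ and $\mathcal T=-i\partial_t-\widetilde M$. The contribution of $\Gamma_\alpha$ to $\mathfrak b_M(V)$ is $\int_0^{2\pi}\langle\mathcal TV,V\rangle\,dt$.

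The solution of $Y'=i\widetilde MY$, $Y(0)=I$, is unitary. Choose orthonormal eigenvectors $y_l$ of $Y(2\pi)$, with eigenvalues $e^{-2\pi i\delta_l}$ and $\delta_l\in[0,1)$. The matrix $G_\alpha(t)$ with columns $e^{i\delta_lt}Y(t)y_l$ is smooth, periodic and unitary, and
$$G_\alpha^{-1}\mathcal TG_\alpha=-i\partial_t+\operatorname{diag}(\delta_l).\tag{3.1}$$
By Liouville's formula,
$$\iota_\alpha(M):=\operatorname{wind}\det G_\alpha=\frac1{2\pi}\int_{\Gamma_\alpha}\operatorname{tr}M\,ds+\sum_l\delta_l\ \ge\ \Big\lceil\frac1{2\pi}\int_{\Gamma_\alpha}\operatorname{tr}M\,ds\Big\rceil.\tag{3.2}$$

**Lemma 7.** *Let $\mathcal P=\bar\partial+\mathcal A$, where $\mathcal A$ is a smooth triangular $k\times k$ matrix function on $\overline\Omega$.*

*(i) If $\mathcal PV=0$ and $V|_\Gamma=0$, then $V=0$.*

*(ii) Let $M$ be smooth and Hermitian on $\Gamma$, and let $X\subset C^\infty(\overline\Omega;\mathbb C^k)$ be a finite-dimensional space. There is a space $\mathcal V\subset C^\infty(\overline\Omega;\mathbb C^k)$ with $\mathcal P\mathcal V\subset X$ and*
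$$\dim\mathcal V\ge\dim X-kd+\sum_\alpha\iota_\alpha(M),$$
*such that $\mathfrak b_M(V)<0$ whenever $V\in\mathcal V$ and $V|_\Gamma\ne0$.*

*Proof.* The scalar equation $\bar\partial\varphi=f$ is solvable in $C^\infty(\overline\Omega)$: extend $f$ and take its Cauchy transform. Solving such equations successively, we obtain a smooth triangular matrix $F$ with $\mathcal PF=0$ and diagonal entries $e^{\varphi_j}$. Then $\mathcal P(Fx)=F\bar\partial x$, which proves (i). Also, $\det F$ has winding number zero on each $\Gamma_\alpha$.

For (ii), choose a space $\widetilde X$ of smooth functions that $F\bar\partial$ maps isomorphically onto $X$. Let $\Omega_\alpha\supset\Omega$ be the component of $\widehat{\mathbb C}\setminus\Gamma_\alpha$ containing $\Omega$. Let $\zeta_\alpha$ be a Riemann map of $\Omega_\alpha$ onto the unit disc, with $\zeta_\alpha(\infty)=0$ for $\alpha\ge1$. These maps extend to smooth diffeomorphisms of the closures [9, Theorems 3.5–3.6]. Parametrize $\Gamma_\alpha$ by $\zeta_\alpha=e^{it}$.

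For $\xi\in\widetilde X$ and $h_0,\dots,h_d\in\mathbb H$, with $h_\alpha(0)=0$ when $\alpha\ge1$, put
$$V=F\Big(\xi+\sum_\alpha h_\alpha\circ\zeta_\alpha\Big).$$
Then $\mathcal PV\in X$. The map $(\xi,h)\mapsto V$ is injective. Indeed, if $V=0$ then $\xi=0$. Each $h_\alpha\circ\zeta_\alpha$ with $\alpha\ge1$ then extends across its hole to an entire function vanishing at infinity. So these terms vanish, and hence $h_0=0$.

Consider the operator
$$(\xi,h)\mapsto\big(\Pi_+(G_\alpha^{-1}V|_{\Gamma_\alpha})\big)_{\alpha=0}^d\in\mathbb H^{d+1}.$$
Its diagonal blocks are the Toeplitz operators with symbols $G_\alpha^{-1}F$, of index $\iota_\alpha(M)$. For $\alpha\ge1$ they are restricted to a subspace of codimension $k$. All other blocks are smoothing. So the operator has index $\dim X-kd+\sum_\alpha\iota_\alpha(M)$.

Let $\mathcal V$ consist of the $V$ arising from its kernel. They are smooth by the regularity remark. For $V\in\mathcal V$, each $G_\alpha^{-1}V|_{\Gamma_\alpha}$ has only Fourier modes $n\le-1$. Since $n+\delta_l<0$ for these modes, (3.1) gives the claim. ∎

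## 4. Proofs of Theorems 1 and 5 and the corollaries

**Theorem 5(a).** Here $W_j\ge0$. The equations $p_1=\dots=p_k=0$ form a triangular system $\mathcal PV=0$ for $V=\Sigma U$. Apply Lemma 7 with $X=0$. For $0\ne V\in\mathcal V$, part (i) and (2.5) give
$$Q(u_0)\le\mathfrak b_M(V)<0.$$
In particular $V\mapsto u_0$ is injective on $\mathcal V$. By the variational principle,
$$N_<(H_{A,g},E_{k-1})\ge-kd+\sum_\alpha\iota_\alpha(M).\tag{4.1}$$
Now use (3.2) together with
$$\frac1{2\pi}\int_{\Gamma_\alpha}\operatorname{tr}M\,ds=k\Phi_\alpha+\tfrac{k(k-1)}2\Psi_\alpha-\Phi_{g,\alpha}.\qquad∎$$

**Theorem 5(b).** Use Proposition 6 with $k+1$ components $u_0,\dots,u_k$. Now $W_j\le0$. Let $X_0$ be the span of the Dirichlet eigenfunctions with eigenvalues $\le E_k$. Its elements are smooth on $\overline\Omega$, and $Q\le0$ on $X_0$.

Put $V=(\bar u_1,\dots,\bar u_k)$. After complex conjugation, the equations $r_1=\dots=r_k=0$ become a triangular system
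$$\mathcal PV=\tfrac1{2i}(c_1\bar u_0,0,\dots,0).$$
Let $X$ be the space of these right-hand sides for $u_0\in X_0$, so that $\dim X=\dim X_0$.

Let $M'$ be $M$ with its zeroth row and column removed. Since $u_0|_\Gamma=0$,
$$\mathfrak b_M(\Sigma U)=-2\,\mathfrak b_{-\overline{M'}}(V).$$
By (3.2), $\iota_\alpha(-\overline{M'})\ge-\lfloor k\Phi_\alpha+\frac{k(k+1)}2\Psi_\alpha\rfloor$.

Suppose the asserted bound fails. Then Lemma 7 gives $V\ne0$ and $u_0\in X_0$ such that all $r_j$ vanish and $\mathfrak b_M(\Sigma U)\ge0$, with equality only if $V|_\Gamma=0$. The left side of (2.5) is $\le0$. Hence all $p_j$ vanish and $U|_\Gamma=0$. Lemma 7(i) gives $U=0$, a contradiction. ∎

Theorem 1 is the case $\rho=1$, $\kappa=0$.

**Corollary 3.** For smooth bounded domains this is Theorem 1 with $b=B$. In general, take $A=\frac B2(-x_2,x_1)$. Let $\zeta$ be a Riemann map of $\Omega$ onto the unit disc, and let $\Omega_r=\{|\zeta|<r\}$. Every finite-dimensional subspace of $C_c^\infty(\Omega)$ is supported in some $\Omega_r$. This gives the Dirichlet statement.

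For the Neumann statement, let $n=\lceil kB|\Omega|/2\pi\rceil$. For $r$ near $1$, the domain $\Omega_r$ has $n$ orthonormal eigenfunctions with eigenvalues below $(2k-1)B$. Extend them to $\Omega$ by the reflection $\zeta\mapsto r^2/\bar\zeta$. The extensions are bounded functions, and their Dirichlet integrals at most double.

The compact embedding implies $\|u\|_{L^2(\Omega)}\le C(\|\nabla u\|_{L^2(\Omega)}+\|u\|_{L^2(\Omega_{1/2})})$. So the extensions are bounded in $H^1(\Omega)$ as $r\to1$. Along a subsequence they converge weakly in $H^1$ and strongly in $L^2$, and the limits are orthonormal. By lower semicontinuity on each fixed $\Omega_{r_0}$, the Rayleigh quotient of $L^N$ is at most $(2k-1)B$ on their span. ∎

**Corollary 4.** Let $\lambda>0$ satisfy $\lambda|\Omega|>4\pi n+2\int_\Gamma g$. Take $B=\lambda/(2k)$ and $A=\frac B2(-x_2,x_1)$. Then $k\Phi-\Phi_g>n$. By Theorem 1(a), the $(n+1)$-st eigenvalue of $H_{A,g}$ is less than $\lambda$. As $k\to\infty$, $A$ and $B$ tend to zero uniformly, so this eigenvalue tends to $\lambda_{n+1}$. ∎

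## 5. A reduction, and the disc

From now on $d=0$, $\rho=1$, $\kappa=0$ and $B=b$ is constant, so $c_j^2=2B(k-j)$ and $W_j=0$. By (4.1) and (3.2),
$$N\ge\iota:=k\Phi-\Phi_g+\sum_l\delta_l.$$
It remains to prove the upper bounds in Theorem 2.

Both $N$ and the $\delta_l$ are gauge invariant. Let $\Delta\psi=1$ in $\Omega$ with $\psi|_\Gamma=0$, and take $A=B(-\partial_2\psi,\partial_1\psi)$. Then
$$a=-2ie^{-B\psi}\bar\partial e^{B\psi},\qquad a^\dagger=-2ie^{B\psi}\partial e^{-B\psi}.$$
Let $\mathbf e_0,\dots,\mathbf e_{k-1}$ be the standard basis. Define $\mathcal C\mathbf e_0=0$ and $\mathcal C\mathbf e_j=c_j\mathbf e_{j-1}$. Put $D=a-\mathcal C$ and $D^\dagger=a^\dagger-\mathcal C^{\mathsf T}$. Then
$$DU=(p_1,\dots,p_k),\qquad D^\dagger U=(a^\dagger u_0,r_1,\dots,r_{k-1}),$$
and
$$(DD^\dagger-D^\dagger D)U=2kB\,u_0\mathbf e_0.\tag{5.1}$$
Identity (2.5) becomes
$$\widetilde Q(U):=Q(u_0)+\sum_j\|r_j\|^2=\|DU\|^2+\mathfrak b_M(\Sigma U).\tag{5.2}$$
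The *jet* $\mathcal Ju$ of a function $u$ is the vector with $u_0=u$ and $u_j=au_{j-1}/c_j$. It satisfies $D\mathcal Ju=\gamma(a^ku)\mathbf e_{k-1}$, where $\gamma=(c_1\cdots c_{k-1})^{-1}$.

**Lemma 8.** *The space $\mathcal S=\{u\in C^\infty(\overline\Omega):a^\dagger a^ku=0\}$ contains an $N$-dimensional subspace on which $\widetilde Q(\mathcal Ju)$ is negative definite.*

*Proof.* Let $u_0\ne0$ lie in the span of the first $N$ eigenfunctions. Solve $r_1=\dots=r_{k-1}=0$ successively, linearly in $u_0$. The resulting $U$ has $\widetilde Q(U)=Q(u_0)<0$.

The form $\|D\cdot\|^2$ is coercive on $H_0^1$, because $D$ is conjugate to $-2i\bar\partial$ by a smooth invertible matrix. Let $U^*$ minimize $\|D\cdot\|$ among vectors with the boundary values of $U$. Then $D^\dagger DU^*=0$, so $U^*$ is smooth by elliptic regularity. Also $\widetilde Q(U^*)\le\widetilde Q(U)<0$.

Let $u$ be the zeroth component of $U^*$, and put $Z=U^*-\mathcal Ju$. The zeroth component of $Z$ vanishes, so (5.1) gives
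$$D(D^\dagger Z)=D^\dagger DZ=-\gamma(a^\dagger a^ku)\mathbf e_{k-1}.$$
Thus $D^\dagger Z$ is the jet of its zeroth component, which is zero. Hence $D^\dagger Z=0$ and $u\in\mathcal S$.

It follows that $\mathcal Ju$ and $U^*$ have the same zeroth component and the same $r_j$. So $\widetilde Q(\mathcal Ju)=\widetilde Q(U^*)<0$. The map $u_0\mapsto u$ is linear, and this strict inequality shows that it is injective. ∎

**Proof of Theorem 2(b).** Centre the disc at $0$ and let $t$ be the polar angle. Say that $U$ lies in *sector* $m$ if each $u_j$ has angular momentum $m+j$. For such $U$ we can write $\Sigma U|_\Gamma=(e^{imt}\tau^j\xi_j)_j$ with $\xi\in\mathbb C^k$.

Conjugation by $\operatorname{diag}(\tau^j)$ turns $\mathcal T$ into $-i\partial_t-\mathsf J$. Therefore
$$\mathfrak b_M(\Sigma U)=2\pi\langle(m-\mathsf J)\xi,\xi\rangle,\qquad\delta_l=\lceil\nu_l\rceil-\nu_l.\tag{5.3}$$
Taking the trace of $\mathsf J$ gives $\iota=\frac{k(k-1)}2+\sum_l\lceil\nu_l\rceil$.

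We have $\nu_l>-k$ for all $l$. Indeed, $2\sqrt{(k-j)\Phi}\le\Phi+k-j$, so conjugation by $\operatorname{diag}(\sqrt2,1,\dots,1)$ makes $\mathsf J+k$ strictly diagonally dominant, with positive diagonal.

Let $n_m$ count the eigenvalues of $L^N$ below $(2k-1)B$ with angular momentum $m$. If $m\le-k$, the radial potential satisfies $(m/r-Br/2)^2\ge2kB$, so $n_m=0$.

Let $m>-k$. The proof of Lemma 8 can be carried out within sector $m$: project $U$ onto that sector, and note that the remaining steps commute with rotations. For the resulting $u\in\mathcal S$, the function $e^{-B\psi}a^ku$ is antiholomorphic with angular momentum $m+k>0$, so it vanishes. We obtain an $n_m$-dimensional space $\mathcal U$ in sector $m$ on which $DU=0$ and $\mathfrak b_M(\Sigma U)$ is negative definite.

Put $m_-=\max(0,-m)$. The vectors
$$e^{B\psi}\exp\big(\tfrac i2z\,\mathcal C^{\mathsf T}\big)\,\bar z^{\,m_--j}\,\mathbf e_j\qquad(1\le j\le m_-)$$
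span an $m_-$-dimensional space $\mathcal Z$ in sector $m$. Every $Z\in\mathcal Z$ has vanishing zeroth component and satisfies $D^\dagger Z=0$. So $Z$ is $\widetilde Q$-orthogonal to every vector, and $DZ\ne0$ if $Z\ne0$.

By (5.2), the form $\mathfrak b_M(\Sigma\,\cdot)$ is negative definite on $\mathcal Z$, and it makes $\mathcal Z$ orthogonal to $\mathcal U$. Now (5.3) gives $n_m+m_-\le\#\{l:\nu_l>m\}$. Summing over $m>-k$,
$$N\le\sum_l\big(\lceil\nu_l\rceil+k-1\big)-\frac{k(k-1)}2=\iota.\qquad∎$$

## 6. Strong fields: proof of Theorem 2(a)

Put $\iota'=\iota+\#\{l:\delta_l<B^{-P}\}$. By Lemma 8, it suffices to show that $\widetilde Q(\mathcal Ju)\ge0$ on a subspace of $\mathcal S$ of codimension at most $\iota'$. We do this by splitting $u$ into a thin boundary layer and an approximate solution of $a^ku=0$.

Let $\zeta$ be a Riemann map of $\Omega$ onto the unit disc, and parametrize $\Gamma$ by $\zeta=e^{it}$. Boundary norms use $dt$. By Hopf's lemma $\partial_{\mathbf n}\psi>0$. Hence
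$$\widetilde M=B\vartheta(t)I+O(B^{1/2}),$$
with all derivatives, for a fixed smooth function $\vartheta>0$.

In the construction of the boundary gauge, replace each $\delta_l<B^{-P}$ by $\delta_l+1$. This gives a unitary loop $G$ with $\operatorname{wind}\det G=\iota'$. By (3.1), the space $G\mathbb H$ has an orthonormal basis of eigenfunctions of $\mathcal T$. Their eigenvalues are $\ge B^{-P}$, and at most $k$ of them lie in any half-open unit interval.

Put $\omega_m=B+m$ for integers $m\ge0$. Step 2 involves a large fixed integer $L$. Constants may depend on $L$, but not on $B$, $m$ or the functions being estimated. A function or number is called $O_\infty(\lambda)$ if, for each prescribed $\ell$, its $C^\ell$ norm is at most $CB^{-\ell}\lambda$ once $L$ is large enough and then $B$ is large enough.

**Step 1: elements of $G\mathbb H$ have almost no negative frequencies.** For $f\in G\mathbb H$, a smooth matrix function $\Xi$, $m\ge0$ and $\ell\ge1$, we claim
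$$\Big|\int_0^{2\pi}e^{imt}\,\Xi f\,dt\Big|\le C_\ell\,\omega_m^{1-\ell}\|\Xi\|_{C^\ell}\|f\|.\tag{6.1}$$

First let $f$ be a basis eigenfunction with eigenvalue $\mu$. Then $y=e^{imt}f$ solves $-iy'=Ry$, where $R=m+\mu+\widetilde M\ge c(\omega_m+\mu)$. The matrix $R^{-1}$ and all its derivatives are $O((\omega_m+\mu)^{-1})$. Applying the identity $\int\Xi y=i\int(\Xi R^{-1})'y$ a total of $\ell$ times bounds the integral by $C_\ell(\omega_m+\mu)^{-\ell}\|\Xi\|_{C^\ell}$. Summing over the basis by Cauchy–Schwarz proves (6.1).

Let $F=\Sigma\exp(\frac i2\bar z\,\mathcal C)$. Since $\mathcal C$ is nilpotent, $\det F$ is constant and all $C^\ell$ norms of $F^{\pm1}$ are $O(B^{k/2})$. By (6.1),
$$\Pi_-F^{-1}f=O_\infty(\|f\|)\qquad(f\in G\mathbb H).\tag{6.2}$$
Define $\Lambda:G\mathbb H\to\mathbb H$ by $\Lambda f=\Pi_+F^{-1}f$. If $\Lambda f=0$, then $f=F\Pi_-F^{-1}f=O_\infty(\|f\|)$, so $f=0$ for large $B$. By the Gohberg–Krein theorem, the range of $\Lambda$ therefore has codimension exactly $\iota'$.

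**Step 2: a boundary layer.** Put $w_m=e^{B\psi}\bar\zeta^{\,m}$. Near $\Gamma$,
$$a(w_mx)=-2i\,w_m(\bar\partial+\sigma_m)x,\qquad\sigma_m=2\bar\partial\big(B\psi+m\log|\zeta|\big).$$
Both $\psi$ and $\log|\zeta|$ vanish on $\Gamma$ and have positive normal derivative there. So in a fixed collar $|\sigma_m|\ge c\,\omega_m$, and $\sigma_m^{-1}$ is $O(\omega_m^{-1})$ with all derivatives.

The operator $R_m=\sigma_m^{-1}\sum_{j=0}^{L-1}(-\bar\partial\circ\sigma_m^{-1})^j$ satisfies
$$(\bar\partial+\sigma_m)R_m=1-(-\bar\partial\circ\sigma_m^{-1})^L.$$
Put $x_m=(\frac i2R_m)^k1$. Telescoping shows that, with all derivatives,
$$x_m=O(\omega_m^{-k}),\qquad(-2i)^k(\bar\partial+\sigma_m)^kx_m=1+O(\omega_m^{-L}).$$

Let $\chi$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Define
$$v_m=\chi\big(B^{3/4}\operatorname{dist}(\cdot,\Gamma)\big)\,w_mx_m,\qquad\epsilon_m=w_m-a^kv_m.$$
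Derivatives of $w_m$ of order $\ell$ are $O(\omega_m^\ell)$. Where the cutoff differs from $1$, they carry an additional factor $e^{-c\omega_mB^{-3/4}}\le e^{-c\omega_m^{1/4}}$. Hence, for every $\ell$,
$$\|\epsilon_m\|_{C^\ell}\le C\omega_m^{\ell-L},\qquad\Sigma\mathcal Jv_m|_\Gamma=e^{-imt}\,\Xi_m\quad\text{with}\quad\|\Xi_m\|_{C^\ell}\le C.\tag{6.3}$$

Now let $u\in\mathcal S$ and $w=a^ku$. Since $a^\dagger w=0$ and $w$ is smooth on $\overline\Omega$, we have $w=\sum_{m\ge0}h_mw_m$ with rapidly decreasing coefficients. Put
$$v=\sum_mh_mv_m,\qquad\epsilon=\sum_mh_m\epsilon_m.$$
These functions are smooth and depend linearly on $u$, and $a^k(u-v)=\epsilon$.

The function $v$ vanishes outside a collar of width $B^{-3/4}$. Integration along normals and the diamagnetic inequality give
$$B^{3/2}\|v\|^2+B^{3/4}\|v\|_\Gamma^2\le C\|(-i\nabla-A)v\|^2.$$
So for large $B$,
$$\widetilde Q(\mathcal Jv)\ge Q(v)\ge\|v\|^2.\tag{6.4}$$

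**Step 3: $v$ controls the coefficients.** Let $\beta_m$ be a smooth real radial bump on the unit disc, with integral $1$, supported in $1-2/\omega_m<|\zeta|<1-1/\omega_m$. Choose it with $\|\beta_m\|_{C^\ell}\le C_\ell\,\omega_m^{\ell+1}$. Put
$$\eta_m=e^{-B\psi}|\zeta'|^2\zeta^{-m}\beta_m(\zeta)\in C_c^\infty(\Omega).$$
Then $\langle w,\eta_m\rangle=h_m$. The factors $e^{-B\psi}$ and $\zeta^{-m}$ are uniformly bounded on the support of $\eta_m$. Hence
$$|h_m|=\big|\langle v,(a^\dagger)^k\eta_m\rangle+\langle\epsilon,\eta_m\rangle\big|\le C\omega_m^{k+1}(\|v\|+\|\epsilon\|).$$
Inserting this into the series for $\epsilon$ and using (6.3) gives $\epsilon=O_\infty(\|v\|+\|\epsilon\|)$. Absorbing $\|\epsilon\|$, we obtain
$$\epsilon=O_\infty(\|v\|),\qquad|h_m|\le C\omega_m^{k+1}\|v\|.\tag{6.5}$$

**Step 4: positivity.** Integration by parts in $\arg\zeta$ gives, for smooth $\varphi$,
$$\Big|\int_\Omega\zeta^m\varphi\,dx\Big|\le C_\ell(1+m)^{-\ell}\|\varphi\|_{C^\ell}.\tag{6.6}$$
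Put $X=e^{B\psi}F^{-1}\Sigma\mathcal J(u-v)$. Then
$$\bar\partial X=\tfrac i2\gamma\,e^{B\psi}\epsilon\,F^{-1}\Sigma\,\mathbf e_{k-1}=O_\infty(\|v\|).$$
Stokes' formula $\int_\Gamma X\zeta^m\,d\zeta=2i\int_\Omega(\bar\partial X)\zeta^m\zeta'\,dx$ and (6.6) give $\Pi_-(X|_\Gamma)=O_\infty(\|v\|)$.

Restrict to those $u\in\mathcal S$ for which $\Pi_+(X|_\Gamma)=\Lambda f$ for some $f\in G\mathbb H$. By Step 1, they form a subspace of codimension at most $\iota'$. The function $f$ is smooth by the regularity remark in Section 3. With $V=\Sigma\mathcal Jv|_\Gamma$ we have
$$\Sigma\mathcal Ju|_\Gamma=V+f+e,\qquad e=F\,\Pi_-\big(X|_\Gamma-F^{-1}f\big)=O_\infty(\|v\|+\|f\|),$$
where we used (6.2). By (5.2),
$$\begin{aligned}\widetilde Q(\mathcal Ju)={}&\widetilde Q(\mathcal Jv)+\langle\mathcal Tf,f\rangle\\&+\gamma^2\big(2\operatorname{Re}\langle w,\epsilon\rangle-\|\epsilon\|^2\big)+2\operatorname{Re}\langle f,\mathcal TV\rangle+2\operatorname{Re}\langle V+f,\mathcal Te\rangle+\langle e,\mathcal Te\rangle.\end{aligned}$$

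Every term in the second line is $O_\infty(\|v\|^2+\|f\|^2)$:

- For $\langle w,\epsilon\rangle$, expand $w=\sum h_mw_m$ and use (6.5) and (6.6) with $\ell=k+3$.
- For $\langle f,\mathcal TV\rangle$, note that $\mathcal T(e^{-imt}\Xi_m)$ is $e^{-imt}$ times a function whose $C^\ell$ norms are all $O(\omega_m)$. Then use (6.1) and (6.5).
- For $\langle V,\mathcal Te\rangle$, expand $V=\sum h_me^{-imt}\Xi_m$, integrate by parts $k+3$ times, and use (6.3) and (6.5).
- The remaining terms are handled by Cauchy–Schwarz.

Choose $L$ so that these errors total at most $CB^{-P-1}(\|v\|^2+\|f\|^2)$. By (6.4) and the lower bound on $\mathcal T$ in $G\mathbb H$,
$$\widetilde Q(\mathcal Ju)\ge\|v\|^2+B^{-P}\|f\|^2-CB^{-P-1}\big(\|v\|^2+\|f\|^2\big)\ge0$$
for all large $B$. Lemma 8 gives $N\le\iota'$. ∎

## References

1. S. Fournais, R. L. Frank, M. Goffeng, A. Kachmar, M. Sundqvist, *Counting negative eigenvalues for the magnetic Pauli operator*, arXiv:2307.16079.
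2. R. L. Frank, M. Loss, T. Weidl, *Pólya's conjecture in the presence of a constant magnetic field*, J. Eur. Math. Soc. 11 (2009), 1365–1383.
3. R. L. Frank, *Remarks on eigenvalue estimates and semigroup domination*, arXiv:0903.0561.
4. M. Baur, *Exact eigenvalue counts for the disk*, arXiv:2611.38739.
5. Q. Tang, Z. Wang, *Strict Dirichlet Pólya inequality for simply connected planar domains*, arXiv:2610.13139.
6. Q. Tang, Z. Wang, *Strict Neumann Pólya inequality for simply connected planar Lipschitz domains*, arXiv:2612.14211.
7. M. Baur, *Exact Weyl formula for rectifiable Jordan domains*, arXiv:2612.01944.
8. A. Böttcher, B. Silbermann, *Analysis of Toeplitz Operators*, 2nd ed., Springer, 2006.
9. Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.
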